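\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\P{\mathbb P}
\def\k{\mathbb K}\def\T{\mathbb T}\def\hT{\widehat T}\def\Sh{\mathbb S}
\def\FF{\mathscr F}\def\KK{\mathcal K}\def\B{\mathcal B}
\def\m{\mathfrak m}\def\p{\mathfrak p}\def\g{\mathfrak g}\def\fu{\mathfrak u}
\def\eu{\mathsf e}\def\eps{\varepsilon}\def\a{\alpha}
\def\Frac{\mathrm{Frac}}\def\Yin{Y^{\mathrm{in}}}
\def\la{\langle}\def\ra{\rangle}

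\begin{document}

\title[Floer cohomology at all slopes]{Floer cohomology of symplectic $\C^*$-manifolds\\ at all slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a Calabi--Yau or Fano variety with a contracting torus action, projective over an affine variety. We determine the Hamiltonian Floer cohomology of $Y$ at every slope, with all continuation maps, from genus zero equivariant Gromov--Witten invariants. The answer is an explicit module cut out by a shift operator. This gives a formula for the Ritter--\v{Z}ivanovi\'c filtration on quantum cohomology at all periods, valid for instance for conical symplectic resolutions and Higgs moduli spaces. We compute the filtration completely for every contracting action on the Springer resolution $T^*(G/B)$: its proper ideals are the kernels of restriction to Springer fibres.
\end{abstract}

\maketitle
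\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $Y$ be a symplectic $\C^*$-manifold with moment map $H$. Ritter and \v{Z}ivanovi\'c \cite{RZ1} constructed Floer cohomology groups $HF^*(pH)$ for generic slopes $p>0$. The kernels of the continuation maps $QH^*(Y)\to HF^*(pH)$ form a filtration $\FF^p$ of quantum cohomology by ideals. This filtration is the central invariant of the series \cite{RZ1,RZ2,RZ3,RZ4}. Its main examples are conical symplectic resolutions, Higgs moduli spaces and crepant resolutions of quotient singularities.

For an integer $p$, the ideal $\FF^p$ is the annihilator of the $p$-th power of a Gromov--Witten invariant, the Seidel element. In the examples just listed, however, much of the filtration is created at fractional periods, where there is no Seidel element. There one has bounds on ranks coming from the grading \cite{RZ1}, and spectral sequences which settle individual examples \cite{RZ2}. The paper \cite{RZ4}, which is our starting point, proves inclusions between the filtrations of commuting actions. No general method of computing the filtration has been available; see \cite{MZ} for a recent account of the difficulty.

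We show that Gromov--Witten theory determines the fractional periods too, provided one works equivariantly for both the action on $Y$ and the rotation of loops. The Seidel element then becomes a matrix, the shift operator, whose determinant is a product of linear forms indexed by periods. The Floer groups are the intermediate modules in the corresponding factorisation of that matrix.

\subsection{Equivariant projective morphisms and shift operators}\label{ss:setting}
We work with the class of spaces studied in \cite{RZ4}. Let $Y$ be a smooth connected non-compact variety with an action of an algebraic torus $\T$, and let $\pi:Y\to X$ be an equivariant projective morphism onto an affine variety. Let $N$ be the lattice of cocharacters of $\T$. We assume that some $\sigma\in N$ is {\bf contracting}: all limits $\lim_{t\to0}\sigma(t)y$ exist, and the fixed locus of $\sigma$ is compact. The K\"ahler form $\omega$ is pulled back from an equivariant embedding into the product of an affine space and a projective space. We assume that $Y$ is {\bf Calabi--Yau or Fano}, meaning $c_1(Y)\in\R_{\geq0}[\omega]$. Coefficients are in the Novikov field $\k$, with variable $T$ and real exponents, over a field of characteristic zero.

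Each $v\in N_\R$ determines a Hamiltonian $H_v$, which generates the flow $\exp(tv)$. Fix a proper map
$$\Upsilon=(\Upsilon_1,\ldots,\Upsilon_r):Y\to\C^r$$
whose components are non-constant homogeneous functions on $X$, of weights $w^1,\ldots,w^r$. For example, one can take generators of $\C[X]$. We write $v\leq v'$ if $\la v,w^j\ra\leq\la v',w^j\ra$ for all $j$, and $v>0$ if $\la v,w^j\ra>0$ for all $j$. A cocharacter is contracting precisely when it is $>0$. The {\bf walls} are the hyperplanes $\la v,w^j\ra=k$ for $k\in\Z$, and $v$ is {\bf generic} if it lies on no wall. For generic $v>0$, put
$$\FF(v):=\ker\big(c^*:QH^*(Y)\to HF^*(H_v)\big).$$
The filtration of a contracting action $\sigma$ is $\FF^p_\sigma=\FF(p^+\sigma)$, where $p^+$ is slightly larger than $p$.

Let $\hT=\T_\R\times S^1$, where $\T_\R\subset\T$ is the compact torus and $S^1$ rotates loops. Let $R$ be the completion of $H^*(B\hT;\k)$. It is a power series ring in the characters of $\T$ and one further variable $z$, with maximal ideal $\m$. Put
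$$E:=H^*_{\T}(Y;\k)\otimes_{H^*(B\T;\k)}R.$$
This is a free $R$-module, and $E/\m E=QH^*(Y)$. Each $\sigma\in N$ defines an automorphism $f\mapsto f^\sigma$ of $R$, by $z^\sigma=z$ and $w^\sigma=w-\la\sigma,w\ra z$ for characters $w$. For $\sigma\geq0$ there is a {\bf shift operator}
$$\Sh_\sigma:E\to E,\qquad \Sh_\sigma(fy)=f^\sigma\,\Sh_\sigma(y),$$
which counts holomorphic sections of the $Y$-bundle over $\P^1$ clutched by $\sigma$ \cite{OP,BMO,MO,Ir,LJ21}. It can be computed from equivariant quantum multiplication by $[\omega]$ and the normal bundle of the fixed locus; see \eqref{eq:iritani}.

\subsection{Floer cohomology at all slopes}

\begin{thm}\label{thm:main}
Let $v>0$ be generic, and choose $\sigma\in N$ with $\sigma\geq v$. Put
$$\eu_v:=\prod_{j=1}^r\ \prod_{0<k<\la v,w^j\ra}(w^j+kz),\qquad\qquad
\KK_v:=\{y\in E:\ \Sh_\sigma(y)\in \eu_v^\sigma\,E\}.$$
Then $\KK_v$ is a free $R$-module which does not depend on $\sigma$, and
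$$HF^*(H_v)\cong\KK_v/\m\KK_v.$$
The map $c^*:QH^*(Y)\to HF^*(H_v)$ is induced by $\eu_v:E\to\KK_v$. For $v\leq v'$, the continuation map is induced by $\eu_{v'}/\eu_v:\KK_v\to\KK_{v'}$. In particular,
$$\FF(v)=\{\,y \bmod \m E\ :\ y\in E,\ \ \eu_v\,y\in\m\KK_v\,\}.$$
More generally, for each subtorus $\Gamma\subset\hT$, the $\Gamma$-equivariant Floer cohomology and its continuation maps are obtained from the $\KK_v$ by restricting the equivariant parameters to $\Gamma$.
\end{thm}

Thus the filtrations and barcodes of \cite{RZ1} are determined by linear algebra over $R$ from the shift operator. By taking $\Gamma$ to be a circle, so are the equivariant filtrations and Hilbert--Poincar\'e polynomials of \cite{RZ3}.

\begin{ex}
Let $\T=\C^*$ act on $Y=\C$ with weight $2\chi$, where $\chi$ is the standard character. For $\sigma=1$ we have $\Sh_\sigma(1)=2\chi(2\chi-z)$. If $\frac12<v<1$, then $\eu_v=2\chi+z$ and $\eu_v^\sigma=2\chi-z$. So $\KK_v=E$, and $c^*$ is the reduction modulo $\m$ of multiplication by $2\chi+z$. The unit therefore dies at period $\frac12$.
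\end{ex}

Theorem \ref{thm:main} comes from the following structure theorem, which holds for all slopes, positive or not. We call $w^j+kz\in R$ the {\bf linear form} of the wall $\la v,w^j\ra=k$.

\begin{thm}\label{thm:lattices}
For every generic $v\in N_\R$, the $R$-module $L_v:=HF^*_{\hT}(H_v)$ is free of rank $\dim H^*(Y)$. The continuation maps embed all the $L_v$ in $V:=E\otimes_R\Frac(R)$, with the following properties.
\begin{enumerate}
\item If $v>0$ is small, then $L_v=E$.
\item The shift operators extend to semilinear automorphisms $\Sh_\sigma$ of $V$, defined for all $\sigma\in N$, and $\Sh_\sigma(L_{v+\sigma})=L_v$.
\item Let $\p\subset R$ be a prime ideal. If $v$ and $v'$ are not separated by a wall whose linear form lies in $\p$, then $(L_v)_\p=(L_{v'})_\p$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:consequences}
For generic $v$ we have $\dim HF^*(H_v)=\dim H^*(Y)$, and $HF^*_\Gamma(H_v)$ is free for every subtorus $\Gamma\subset\hT$. If $v,v'>0$ are generic and $\lfloor\la v,w^j\ra\rfloor\leq\lfloor\la v',w^j\ra\rfloor$ for all $j$, then $\FF(v)\subset\FF(v')$.
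\end{cor}

No assumption on odd cohomology is made here. The last statement strengthens the comparison theorem of \cite{RZ4}, which needs the same inequalities without the integer parts.

\subsection{The Springer resolution}\label{ss:springer}
Let $G$ be a semisimple group of adjoint type, with maximal torus $A$, roots $\Phi$, Weyl group $W$ and flag variety $\B$. Let $\pi:Y=T^*\B\to\g$ be the Springer map, and $\B_e=\pi^{-1}(e)\subset\B$ the Springer fibre of a nilpotent element $e$. The torus $\T=A\times\C^*$ acts on $Y$, where $\C^*$ scales the cotangent fibres by a character $\hbar$. We write $v=(x,h)\in\mathfrak a_\R\times\R$. We take $\Upsilon$ to consist of the root components of $\pi$, which have weights $\hbar+\a$. Then $v>0$ means that $h>|\a(x)|$ for all $\a\in\Phi$. Here $QH^*(Y)=H^*(\B;\k)$.

\begin{thm}\label{thm:springer}
Let $v=(x,h)>0$ be generic.
\begin{enumerate}
\item Suppose $h\leq1$. Let $\fu\subset\g$ be the sum of the root spaces $\g_\a$ with $h+\a(x)>1$, and let $e$ be a general element of $\fu$. Then
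$$\FF(v)=\ker\big(H^*(\B)\to H^*(\B_e)\big).$$
\item Suppose $h>1$. Consider the affine hyperplanes $\{\a=n\}\subset\mathfrak a_\R$, where $\a\in\Phi$ and $n\in\Z$ satisfy $|\a(x)-n|<h-1$. If they have a common point, or if there are none, then $\FF(v)=H^{>0}(\B)$. Otherwise $\FF(v)=H^*(\B)$.
\end{enumerate}
\end{thm}

The subspace $\fu$ is spanned by the root directions which make more than one full turn under the time-one flow of $H_v$. Every nilpotent orbit occurs in (1). Indeed, let $x_0\in\mathfrak a_\R$ be the neutral element of an $\mathfrak{sl}_2$-triple for $e$, and take $v=(\delta x_0,1-\frac32\delta)$ for a small rational $\delta>0$. Then $\fu=\g_{\geq2}$, which meets the orbit of $e$ in a dense subset. In type $A$ the ideals in (1) are the Tanisaki ideals \cite{Ta}. Theorem \ref{thm:gkm} describes the Floer groups themselves, at all slopes.

\begin{ex}
Let $G=PGL_3$ and $\sigma=(\rho^\vee,3)$, where $\rho^\vee$ is half the sum of the positive coroots. The weights of $\Upsilon$ are $5,4,4,2,2,1$. The filtration $\FF^p_\sigma$ jumps at $p=\frac15,\frac14,\frac12$, where it becomes $H^{\geq4}$, $H^{\geq2}$ and $H^*$ respectively. Just above $p=\frac15$, Floer cohomology has ranks $1,4,1$ in degrees $0,2,4$. So the grading only forces a line in $H^4(\B)\cong\k^2$ to die, whereas in fact all of it dies.
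\end{ex}

\subsection{The method, and earlier work}
Continuation maps exist only in the direction of increasing slope. The key step, Proposition \ref{prop:coker}, constructs maps in the opposite direction. The maximum principle fails for these, but we show that solutions can only escape along finitely many Fourier modes of $\Upsilon$. Constraining those modes restores compactness, at the cost of an Euler class. It follows that the cokernel of a continuation map is supported on the linear forms of the walls that were crossed. Different walls have coprime linear forms, and this is what allows a single shift operator to determine all the intermediate slopes.

Floer cohomology equivariant for $\hT$, and the Floer-theoretic definition of shift operators, are due to Liebenschutz-Jones \cite{LJ20,LJ21} in the convex case. The closest antecedent of Proposition \ref{prop:coker} is the localisation theorem of \cite{RZ3}, which treats one circle in $\hT$ at a time and is proved by a spectral sequence. Recovering a free module from codimension one data is the method of \cite{CS,GKM}. Euler classes of spaces of Fourier modes are familiar from Coulomb branches \cite{BFN}, and Chan--Chan--Lam \cite{CCL} use a proper map to a representation to control the poles of algebraic shift operators. Algebraic structures indexed by the alcoves of a periodic arrangement appear in \cite{OS,We}.

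Our results are limited to the spaces of Section \ref{ss:setting}. We do not treat non-algebraic symplectic $\C^*$-manifolds, nor those that are neither Calabi--Yau nor Fano.

\section{Equivariant Floer cohomology}\label{sec:floer}

This section lists the standard constructions that we use.

\subsection{The construction}
The torus $\hT$ acts on loops by $((g,\theta)\cdot x)(t)=g\cdot x(t+\theta)$, where $t,\theta\in\R/\Z$. Put $\|\Upsilon\|=\max_j|\Upsilon_j|$ and $\Yin=\{\|\Upsilon\|\leq1\}$, a compact set. {\bf Floer data of slope $v$} consist of a Hamiltonian and an almost complex structure which, outside $\Yin$, equal $H_v$ and the complex structure $I$ of $Y$. For generic $v$, all $1$-orbits of $H_v$ lie in $\Upsilon^{-1}(0)$.

Suppose $u:\R\times S^1\to Y$ solves Floer's equation for data of slope $v(s)$. Put $f=\Upsilon_j\circ u$ and $a(s)=\la v(s),w^j\ra$. On the open set $\{|f|>1\}$ we have
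\begin{equation}\label{eq:linear}
(\partial_s+i\partial_t+2\pi a)f=0,\qquad\textrm{and hence}\qquad \Delta\log|f|=-2\pi a'(s).
\end{equation}
If $a'\leq0$ for all $j$, the maximum principle confines $u$ to $\Yin$. This observation is from \cite{RZ4}. The input of an operation is at $s=+\infty$, so continuation maps increase the slope.

Let $\Gamma\subset\hT$ be a subtorus, and $R_\Gamma$ the completion of $H^*(B\Gamma;\k)$. Approximate $B\Gamma$ by $B_\nu=(\C P^\nu)^{\dim\Gamma}$, with its principal $\Gamma$-bundle $S_\nu$ and a perfect Morse function. Choose Floer data of slope $v$ which depend equivariantly on a point of $S_\nu$. The complex $CF_\nu(v)$ is generated by pairs consisting of a critical point and a $1$-orbit, so it is finite dimensional over $\k$. Its differential counts pairs $(\gamma,u)$, modulo $\Gamma$ and translation, where $\gamma$ is a flowline in $S_\nu$ and $u$ solves Floer's equation for the data at $\gamma(s)$. A class in $H^*(B\Gamma)$ acts by counting the pairs for which $\gamma(0)$ lies over a cycle representing that class. We put
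$$HF^*_\Gamma(H_v)=\varprojlim\nolimits_\nu H^*(CF_\nu(v)).$$

This is the construction of \cite{LJ21}. Convexity is used there to confine solutions, which in our setting is done by \eqref{eq:linear}. For circles $\Gamma$ it is the theory $E^-HF^*$ of \cite{RZ3}. It has the following properties.

\begin{itemize}
\item[(F1)] For generic $v\leq v'$ there are $R_\Gamma$-linear continuation maps $c:HF^*_\Gamma(H_v)\to HF^*_\Gamma(H_{v'})$, compatible with composition and with restriction to subtori. The Morse index in $B_\nu$ gives a spectral sequence of $H^*(B\Gamma)$-modules
$$H^*(B\Gamma)\otimes HF^*(H_v)\Rightarrow HF^*_\Gamma(H_v),$$
which is natural in $\Gamma$.
\item[(F2)] For small $\eps>0$ in $N_\R$, the PSS map identifies $HF^*_{\hT}(H_\eps)$ with $E$, and $HF^*(H_\eps)$ with $QH^*(Y)$.
\item[(F3)] For $\sigma\in N$, the map $x(t)\mapsto\sigma(t)^{-1}x(t)$ induces Seidel isomorphisms \cite{Sei,LJ21}
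$$\mathcal S_\sigma:HF^*_{\hT}(H_{v+\sigma})\to HF^*_{\hT}(H_v),\qquad \mathcal S_\sigma(fy)=f^\sigma\mathcal S_\sigma(y),$$
and likewise non-equivariantly. They commute with continuation maps, and $\mathcal S_\sigma\mathcal S_{\sigma'}=\mathcal S_{\sigma+\sigma'}$ up to a power of $T$.
\item[(F4)] If $\sigma\in N$ is contracting and $p>0$ is irrational, then $\dim HF^*(H_{p\sigma})\leq\dim H^*(Y)$.
\end{itemize}
Property (F4) is from \cite{RZ1}. The $1$-orbits of $H_{p\sigma}$ form the Morse--Bott manifold $Y^\sigma$, the energy spectral sequence starts from $H^*(Y^\sigma)$, and $\dim H^*(Y^\sigma)=\dim H^*(Y)$.

\subsection{Shift operators}\label{ss:shift}
For $\sigma\geq0$ the shift operator is the composite
$$\Sh_\sigma=\mathcal S_\sigma\circ c:\ E=HF^*_{\hT}(H_\eps)\to HF^*_{\hT}(H_{\eps+\sigma})\to HF^*_{\hT}(H_\eps)=E.$$
By gluing, it is the two-point equivariant Gromov--Witten invariant that counts sections of the bundle clutched by $\sigma$ \cite{R14,LJ20,LJ21}. Modulo $z$, it is quantum multiplication by the equivariant Seidel element $\Sh_\sigma(1)$.

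For explicit computations we also use that symplectic and algebraic Gromov--Witten invariants agree \cite{LT,Sie}. This is applied to the finite dimensional approximations of the Borel construction, where the curves being counted stay in a compact set. It identifies $\Sh_\sigma$, up to a scalar in $\k^\times$, with the algebraic shift operator, for which Iritani \cite[Theorem 3.14]{Ir} proves the following formula. Let $\mathcal M=1+O(T^{>0})$ be the solution of
$$zT\partial_T\mathcal M=\mathcal M\circ([\omega]\star)-([\omega]\cup)\circ\mathcal M,$$
whose coefficients are rational in the equivariant parameters. Identify localised equivariant cohomology with that of $Y^\T$. Then
\begin{equation}\label{eq:iritani}
\Sh_\sigma(y)=\mathcal M^{-1}\big(D_\sigma\cdot(\mathcal My)^\sigma\big),\qquad
D_\sigma|_F=T^{H_\sigma(F)}\prod_{\chi,\,x}\frac{\prod_{k\leq0}(\chi+x+kz)}{\prod_{k\leq-\la\sigma,\chi\ra}(\chi+x+kz)}.
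\end{equation}
Here $F$ is a component of $Y^\T$, and $\chi+x$ runs over the equivariant Chern roots of its normal bundle, with $\chi$ the weight. Formula \eqref{eq:iritani} is not used in the proofs of Theorems \ref{thm:main} and \ref{thm:lattices}.

\section{Continuation maps in the wrong direction}\label{sec:wrong}

\subsection{Fourier modes}
Fix generic $v\leq v'$. For each pair $(j,k)$ with $k\in\Z$ and $\la v,w^j\ra<k<\la v',w^j\ra$, consider the function on loops
$$\Theta_{j,k}(x)=\int_0^1e^{-2\pi ikt}\,\Upsilon_j(x(t))\,dt.$$
It has weight $w^j+kz$ under $\hT$. Together, these functions form an equivariant map $\Theta$ from the loop space to a finite dimensional representation $U$ of $\hT$, with Euler class
$$\eu(v,v'):=\prod_{j=1}^r\ \prod_{\la v,w^j\ra<k<\la v',w^j\ra}(w^j+kz).$$

\begin{de}
A {\bf profile} is a smooth function $b:\R\to[0,1]$ with $|b'|\leq2$ such that, for some $\ell\in[1,\infty]$, we have $b=0$ outside $(-\ell-1,0)$ and $b=1$ on $(-\ell,-1)$. It defines the path of slopes $v(s)=v'-b(s)(v'-v)$.
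\end{de}

For $\ell=\infty$ this path has input slope $v'$ and output slope $v$, so it goes in the wrong direction. For $\ell<\infty$ it goes from $v'$ down to $v$ and back. For $\ell=1$ the condition $b=1$ is vacuous.

\subsection{A substitute for the maximum principle}

\begin{lm}\label{lm:C0}
There is a constant $C$, depending only on $v$ and $v'$, with the following property. Suppose $u$ has relatively compact image and solves Floer's equation for data of slope $v(s)$, for some profile. Then
$$\sup\|\Upsilon\circ u\|\leq C\big(1+\|\Theta(u(0,\cdot))\|\big).$$
\end{lm}

\begin{proof}
Fix $j$, and let $f$ and $a(s)$ be as in \eqref{eq:linear}. Then $a(s)\in[a_0,a_1]$, where $a_0=\la v,w^j\ra$ and $a_1=\la v',w^j\ra$. Let $\delta>0$ be the distance from $\{a_0,a_1\}$ to $\Z$. Put
$$M=\max(3,\sup|f|),\qquad g=\max(\log|f|,0),\qquad Z_s=[s,s+1]\times S^1.$$
Below, $C$ denotes various constants that depend only on $v$ and $v'$.

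\emph{Step 1: $f$ almost solves the linear equation.}
By \eqref{eq:linear}, $|\Delta g|\leq C$ on $\{g>0\}$. Let $\phi$ be a cut-off function which equals $1$ on $Z_s$ and is supported within distance $1$ of it. For $\epsilon>0$, the function $\phi^2\max(g-\epsilon,0)$ has compact support in $\{g>0\}$. Multiplying $\Delta g$ by it and integrating by parts gives
$$\int_{g>\epsilon}\phi^2|\nabla g|^2\leq C\log M+C\log M\Big(\int_{g>\epsilon}\phi^2|\nabla g|^2\Big)^{1/2}.$$
Letting $\epsilon\to0$, we get $\|\nabla g\|_{L^2(Z_s)}\leq C\log M$.

Fix a smooth $\beta:[0,\infty)\to[0,1]$ with $\beta=0$ on $[0,1]$ and $\beta=1$ on $[2,\infty)$. Put $y=\beta(|f|)f$, so that $|y-f|\leq2$. By \eqref{eq:linear},
$$\eta:=(\partial_s+i\partial_t+2\pi a)y=f\cdot(\partial_s+i\partial_t)\beta(|f|).$$
This is supported where $1\leq|f|\leq2$, so $|\eta|\leq C|\nabla g|$. Hence
\begin{equation}\label{eq:eta}
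\|\eta\|_{L^2(Z_s)}\leq C\log M\quad\textrm{for all }s.
\end{equation}

\emph{Step 2: the linear estimate.}
The Fourier coefficients of $y$ and $\eta$ in $t$ satisfy
$$y_k'=2\pi(k-a(s))\,y_k+\eta_k,$$
and each $y_k$ is bounded on $\R$. If $k>a_1$, then $k-a\geq\delta$ everywhere, so
$$y_k(s)=-\int_s^\infty\exp\Big(-2\pi\int_s^{s'}(k-a)\Big)\eta_k(s')\,ds'.$$
If $k<a_0$, there is a similar formula with an integral over $(-\infty,s]$. By Minkowski's inequality and \eqref{eq:eta}, all these modes together contribute at most
$$C\int_\R e^{-2\pi\delta|s-s'|}\,\|\eta(s',\cdot)\|_{L^2}\,ds'\leq C\log M$$
to $\|y(s,\cdot)\|_{L^2}$.

There remain the finitely many $k$ with $a_0<k<a_1$. We estimate $y_k$ on each interval in the direction in which the homogeneous solution decays. On $[0,\infty)$ we have $k-a\leq-\delta$, and we integrate forwards from $0$. On $[-\ell,-1]$, if $\ell>1$, we have $k-a\geq\delta$, and we integrate backwards from $-1$. On $(-\infty,-\ell-1]$ we have $k-a\leq-\delta$, and we integrate forwards from $-\infty$, using that $y_k$ is bounded. The intervals $[-1,0]$ and $[-\ell-1,-\ell]$ have length one, and there we use Gr\"onwall's inequality. This gives $|y_k(s)|\leq C(|y_k(0)|+\log M)$ for all $s$, uniformly in $\ell$. Since $|y-f|\leq2$, we obtain
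\begin{equation}\label{eq:L2}
\sup_s\|f(s,\cdot)\|_{L^2}\leq C\big(\log M+\|\Theta(u(0,\cdot))\|\big).
\end{equation}

\emph{Step 3: the pointwise estimate.}
The continuous function $g\geq0$ satisfies $\Delta g\geq-C$ where it is positive. Hence $\Delta g\geq-C$ everywhere, in the sense of distributions. So the value of $g$ at a point is at most $C$ plus its mean over the unit disc around that point, taken in the universal cover. By Jensen's inequality, $M\leq C(1+\sup_s\|f(s,\cdot)\|_{L^2})$. With \eqref{eq:L2}, this gives
$$M\leq C\big(\log M+\|\Theta(u(0,\cdot))\|\big).$$
The term $C\log M$ can be absorbed into the left-hand side, and the claim follows.
\end{proof}

\subsection{The cokernel of a continuation map}

\begin{prop}\label{prop:coker}
For generic $v\leq v'$ and any subtorus $\Gamma\subset\hT$, the cokernel of $c:HF^*_\Gamma(H_v)\to HF^*_\Gamma(H_{v'})$ is annihilated by the image of $\eu(v,v')$ in $R_\Gamma$. In particular, $c$ is surjective if no wall separates $v$ from $v'$.
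\end{prop}

\begin{proof}
Fix $\nu$, regular Floer data for $CF=CF_\nu(v)$ and $CF'=CF_\nu(v')$, and a continuation chain map $c:CF\to CF'$. Choose a generic equivariant map $\xi:S_\nu\to U$. It is a section of the vector bundle over $B_\nu$ associated to $U$, so its zero set represents $\eu(v,v')$. Therefore multiplication by $\eu(v,v')$ is induced by the chain map $\bar\eu:CF'\to CF'$ which counts pairs $(\gamma,u)$ with $\xi(\gamma(0))=0$. We will find $\k$-linear maps $\rho:CF'\to CF$ and $\psi:CF'\to CF'$ such that
\begin{equation}\label{eq:homotopy}
d\rho-\rho d=0,\qquad c\rho-d\psi-\psi d=\bar\eu.
\end{equation}

\emph{Step 1: the moduli spaces.}
The map $\rho$ counts pairs $(\gamma,u)$ modulo $\Gamma$, where $u$ solves the continuation equation for a profile with $\ell=\infty$, and
\begin{equation}\label{eq:constraint}
\Theta(u(0,\cdot))=\xi(\gamma(0)).
\end{equation}
This condition is $\Gamma$-invariant. The map $\psi$ counts such pairs along a one-parameter family of problems, which has three parts.
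\begin{enumerate}
\item[(a)] Glue the data defining $\rho$ to those defining $c$. This gives profiles $b_\ell$ with $\ell$ running from $\infty$ down to $1$. We keep the condition \eqref{eq:constraint}.
\item[(b)] Use the profiles $\tau b_1$, with $\tau$ running from $1$ to $0$, while deforming the data on $\Yin$ to those of $CF'$. We keep \eqref{eq:constraint}.
\item[(c)] Keep the data of $CF'$, and replace \eqref{eq:constraint} by $\tau\,\Theta(u(0,\cdot))=\xi(\gamma(0))$, with $\tau$ running from $1$ to $0$.
\end{enumerate}
The two ends of this family give $c\rho$ and $\bar\eu$.

\emph{Step 2: compactness.}
The map $\xi$ is bounded, because $S_\nu$ is compact. So Lemma \ref{lm:C0} confines the solutions for $\rho$, (a) and (b) to one compact subset of $Y$. In (c) the slope is constant, and the maximum principle applies. The geometric energy of a solution therefore differs by a bounded amount from its topological energy, which is the exponent of $T$ with which it is counted. Gromov--Floer compactness thus applies at each energy level. The constraint passes to the principal component of a limit, by dominated convergence, even if a bubble forms on the circle $s=0$.

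The constraint is cut out transversely for generic $\xi$. As $c_1(Y)\in\R_{\geq0}[\omega]$, the arguments of \cite{HS} exclude bubbling from the moduli spaces of dimension at most one, provided the data are generic on the region swept out by the solutions. In that case, the boundaries of the one-dimensional moduli spaces give \eqref{eq:homotopy}.

\emph{Step 3: genericity.}
That proviso is not automatic, since solutions may leave $\Yin$ and meet $I$-holomorphic spheres in the fibres of $\Upsilon$. We deal with this by truncating the energy. Choose $\varrho>1$ such that all solutions from Step 1 lie in the open set $\Omega=\{\|\Upsilon\|<\varrho\}$. By the maximum principle, a pseudoholomorphic sphere lies either in $\Yin$ or in a fibre of $\Upsilon$. So broken solutions with bubbles also lie in $\Omega$.

Fix $\mathcal E>0$. Make a generic perturbation of $\xi$, and of all the Floer data within $\Omega$, keeping the Hamiltonians fixed near the $1$-orbits. Lemma \ref{lm:C0}, applied to $\Upsilon/\varrho$, confines the perturbed solutions to a fixed compact set. Hence, by Gromov--Floer compactness, for a sufficiently small perturbation the solutions of energy at most $\mathcal E$ and their limits stay in $\Omega$. The terms of energy at most $\mathcal E$ in $d$, $c$ and $\bar\eu$ count finitely many regular solutions, so a sufficiently small perturbation does not change them. Topological energy is additive under breaking, and it is bounded below independently of $\mathcal E$. So counting solutions of energy at most $\mathcal E$ gives maps $\rho_{\mathcal E}$ and $\psi_{\mathcal E}$ which satisfy \eqref{eq:homotopy}, for the original $d$, $c$ and $\bar\eu$, up to errors whose $T$-adic valuation tends to infinity with $\mathcal E$.

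Now \eqref{eq:homotopy} is a finite system of linear equations over $\k$ in the unknowns $(\rho,\psi)$. The image of a linear map between finite dimensional $\k$-vector spaces is $T$-adically closed. So the system has an exact solution.

\emph{Step 4: the limit.}
We have shown that $\eu(v,v')\,H^*(CF')\subset c(H^*(CF))$ for every $\nu$. Let $y=(y_\nu)\in HF^*_\Gamma(H_{v'})$. The solutions $x_\nu$ of $c(x_\nu)=\eu(v,v')y_\nu$ form an inverse system of non-empty finite dimensional affine spaces. Its limit is non-empty, so $\eu(v,v')y$ lies in the image of $c$.
\end{proof}

\section{Floer cohomology as a family of lattices}\label{sec:lattices}

Recall that $L_v=HF^*_{\hT}(H_v)$. Throughout this section, $\eps>0$ denotes a small element of $N_\R$.

\subsection{Freeness}

\begin{prop}\label{prop:free}
For generic $v$, the module $L_v$ is free of rank $\dim H^*(Y)$. For every subtorus $\Gamma$, restriction induces an isomorphism $L_v\otimes_RR_\Gamma\cong HF^*_\Gamma(H_v)$.
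\end{prop}

\begin{proof}
Put $n=\dim H^*(Y)$. We first show that $\dim HF^*(H_v)\leq n$. By (F3) we may assume $v>0$. The vectors $p\sigma$, with $\sigma$ contracting and $p>0$ irrational, are dense among positive vectors. So we can choose $p\sigma\leq v$ which is not separated from $v$ by a wall. By Proposition \ref{prop:coker} for the trivial group, $HF^*(H_{p\sigma})\to HF^*(H_v)$ is surjective. Now apply (F4).

By the spectral sequence in (F1), $L_v$ is finitely generated. Choose $\sigma\in N$ with $\sigma\geq v$. By (F2) and (F3), $L_{\eps+\sigma}$ is free of rank $n$. By Proposition \ref{prop:coker}, the map $L_v\to L_{\eps+\sigma}$ has torsion cokernel. So $L_v$ has rank at least $n$.

The spectral sequence for $L_v$ starts from a free $H^*(B\hT)$-module of rank $\dim HF^*(H_v)\leq n$. Its limit is the associated graded module of $L_v$, which has the same rank as $L_v$. The image of a first non-zero differential would be a non-zero submodule of a free module. It would have positive rank, and the rank of the limit would be less than $n$. So the spectral sequence degenerates, and $\dim HF^*(H_v)=n$. Thus any lift of a basis of $HF^*(H_v)$ is a basis of $L_v$. Its restriction to $\Gamma$ still lifts a basis of $HF^*(H_v)$, so the spectral sequence for $\Gamma$ degenerates too, and the restricted classes form a basis of $HF^*_\Gamma(H_v)$.
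\end{proof}

\subsection{Walls}

\begin{proof}[Proof of Theorem \ref{thm:lattices}]
For $v\leq v'$, the map $c:L_v\to L_{v'}$ has torsion cokernel, and both modules are free of the same rank. So $c$ is injective, and it becomes an isomorphism over $\Frac(R)$. Any two slopes have a common upper bound. Therefore the continuation maps identify all the spaces $L_v\otimes\Frac(R)$ with $V$. Inside $V$, Proposition \ref{prop:coker} says that
\begin{equation}\label{eq:sandwich}
L_v\subset L_{v'}\subset\eu(v,v')^{-1}L_v\qquad\textrm{for }v\leq v'.
\end{equation}
Claim (1) is (F2). The Seidel isomorphisms commute with continuation maps, so for each $\sigma$ they induce a single semilinear automorphism of $V$. For $\sigma\geq0$ it restricts to $\Sh_\sigma$ on $E$, by definition. This proves (2).

For (3), remove from $N_\R$ the walls whose linear forms lie in $\p$, and let $\mathcal C$ be a component of what remains. It is open and convex. If $v\leq v'$ are generic points of $\mathcal C$, then $\eu(v,v')\notin\p$, so $(L_v)_\p=(L_{v'})_\p$ by \eqref{eq:sandwich}. Each point of $\mathcal C$ has a neighbourhood all of whose points are $\leq$ one generic point of $\mathcal C$: add a small positive vector. So $v\mapsto(L_v)_\p$ extends to a locally constant function on $\mathcal C$, which must be constant.
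\end{proof}

\subsection{The formula}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\eps\leq v$, so that $\eu_v=\eu(\eps,v)$. We claim that
\begin{equation}\label{eq:formula}
L_v=\eu_v^{-1}E\ \cap\ \Sh_\sigma^{-1}(E).
\end{equation}
We have $\Sh_\sigma^{-1}(E)=L_{\eps+\sigma}$ and $\eps\leq v\leq\eps+\sigma$. So the inclusion $\subset$ follows from \eqref{eq:sandwich}.

Conversely, let $y$ lie in the right-hand side, and put $\eu'=\eu(v,\eps+\sigma)$. Then $\eu_vy\in E\subset L_v$, and $\eu'y\in L_v$ by \eqref{eq:sandwich}. The elements $\eu_v$ and $\eu'$ are coprime. Indeed, proportional linear forms define the same wall, and no wall can separate $v$ both from $\eps$ and from $\eps+\sigma$. Write $y$ in a basis of the free module $L_v$. The denominator of each coordinate divides both $\eu_v$ and $\eu'$. Since $R$ is factorial, $y\in L_v$. This proves \eqref{eq:formula}.

As $\Sh_\sigma(\eu_vy)=\eu_v^\sigma\,\Sh_\sigma(y)$, equation \eqref{eq:formula} says that $\KK_v=\eu_vL_v$. So $\KK_v$ is free and independent of $\sigma$. The continuation maps are the inclusions $E\subset L_v\subset L_{v'}$, which correspond to multiplication by $\eu_v$ and by $\eu_{v'}/\eu_v$. The remaining claims follow from Proposition \ref{prop:free}.
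\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:consequences}]
The first statement is Proposition \ref{prop:free}. For the second, it suffices to show $L_v\subset L_{v'}$. A free $R$-module is the intersection of its localisations at the primes $\p$ of height one. Such a prime contains the linear form of at most one wall. If no such wall separates $v$ from $v'$, then $(L_v)_\p=(L_{v'})_\p$. If one does, then by hypothesis $v$ lies on the same side of it as $\eps$, so $(L_v)_\p=E_\p\subset(L_{v'})_\p$.
\end{proof}

\section{The Springer resolution}\label{sec:springer}

\subsection{Notation and shift operators}
We use the notation of Section \ref{ss:springer}. The only nilpotent element whose root components all vanish is zero. By homogeneity, the root components define a finite map on the nilpotent cone, so $\Upsilon$ is proper. For generic $v=(x,h)$, put
$$m_\a:=\lfloor h+\a(x)\rfloor\qquad(\a\in\Phi).$$

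Let $P=R/(\hbar,z)$ be the completion of $H^*(BA;\k)$. We also write $\m$ for its maximal ideal. By Proposition \ref{prop:free}, the $A$-equivariant Floer cohomology is the free $P$-module $\bar L_v=L_v/(\hbar,z)L_v$, and $HF^*(H_v)=\bar L_v/\m\bar L_v$. The prime $(\hbar,z)$ contains none of the linear forms $\hbar+\a+kz$. So by Theorem \ref{thm:lattices}(3), all $L_v$ have the same localisation at it. Restricting to the $A$-fixed points $w\in W$, we may therefore view all $\bar L_v$ as lattices in
$$\bar V=\bigoplus_{w\in W}\Frac(P),$$
and each $\Sh_\sigma$ induces a $P$-linear automorphism $\bar\Sh_\sigma$ of $\bar V$. By \cite{GKM},
$$\bar L_\eps=H^*_A(\B)\otimes P=\{f\in{\textstyle\bigoplus_w}P:\ f_w\equiv f_{s_\a w}\bmod\a\ \textrm{ for all }w,\a\}.$$

Up to a constant, the moment map of $A$ takes the value $w\kappa$ at the fixed point $w$. Here $\kappa\in\mathfrak a_\R^*$ is regular, because $\omega$ is K\"ahler. So
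$$q_{\a,w}:=T^{\la\a^\vee,w\kappa\ra}\neq1\qquad\textrm{for all }\a\textrm{ and }w.$$
Let $\Pi$ be the product of the positive roots.

\begin{lm}\label{lm:seidel}
Let $\sigma$ be a cocharacter of $A$ and let $k\in\Z$. Up to a scalar in $\k^\times$, the operator $\bar\Sh_{(\sigma,k)}$ multiplies $f_w$ by $T^{\la\sigma,w\kappa\ra}\,(\mathrm{sgn}(w)\,\Pi)^k$.
\end{lm}

\begin{proof}
By \cite[Theorem 3.2]{BMO}, quantum multiplication by a divisor on $T^*\B$ agrees with cup product modulo $\hbar$. As divisors generate $H^*_A(\B)$, the $A$-equivariant quantum product is classical. It also follows, by solving the equation for $\mathcal M$ order by order in $T$, that $\mathcal M\equiv1$ modulo $\hbar$.

Both sides of \eqref{eq:iritani} are multiplicative in the cocharacter up to scalars, so that formula holds for all elements of $N$. The shift by $(\sigma,0)$ fixes $\hbar$. Hence $\bar\Sh_{(\sigma,0)}$ is multiplication by $D_{(\sigma,0)}$ at $\hbar=z=0$. There, the weights of $T_wY$ come in pairs $\pm w\a$ with $\a>0$, and each pair contributes $(-1)^{\la\sigma,w\a\ra}$. The total sign is independent of $w$, because $\sum_{\a>0}(w\a-\a)$ lies in twice the root lattice. This proves the claim for $k=0$.

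The operator $\bar\Sh_{(0,1)}$ is multiplication by the Seidel element of the fibrewise action, which has degree $2\dim_\C\B$. A holomorphic section of the clutched bundle maps under $\pi$ to a section of $\g\otimes\mathcal O(-1)$, which must vanish. So the Seidel element is supported on the zero section $\B$. For degree reasons it is a scalar multiple of the class of $\B$, and the scalar is non-zero as $\bar\Sh_{(0,1)}$ is invertible. The restriction of that class to $w$ is the Euler class of $T^*_w\B$, which is $\mathrm{sgn}(w)\Pi$ up to a sign independent of $w$.
\end{proof}

\subsection{Floer cohomology at all slopes}
Write $P_\a$ for the localisation of $P$ at the prime $(\a)$.

\begin{thm}\label{thm:gkm}
Let $v$ be generic, not necessarily positive. For $\a>0$, put $k_\a=\lfloor\frac12(m_\a+m_{-\a})\rfloor$. Then $\bar L_v$ consists of those $f\in\bar V$ which satisfy the following two conditions.
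\begin{enumerate}
\item $\big(\prod_{\a>0}\a^{k_\a}\big)f_w\in P$ for all $w$.
\item If $\a>0$ and $(m_\a,m_{-\a})=(k+n,k-n)$ for integers $k$ and $n$, then for all $w$
\begin{equation}\label{eq:congruence}
q_{\a,w}^{\,n}\,\a^kf_w\equiv(-1)^k\,\a^kf_{s_\a w}\mod\a P_\a.
\end{equation}
\end{enumerate}
The continuation maps are the inclusions between these modules.
\end{thm}

\begin{proof}
As $\bar L_v$ is free, it suffices to find its localisations at the primes of height one in $P$. We apply Theorem \ref{thm:lattices}(3) to their preimages in $R$. If the prime is not generated by a root, its preimage contains the linear form of no wall. The localisation then equals that of $\bar L_\eps$, which is the module of all regular tuples.

The preimage of $(\a)$ contains precisely the forms $\hbar\pm\a+kz$. So the localisation of $\bar L_v$ at $(\a)$ depends only on $(m_\a,m_{-\a})$; call it $\Lambda(m_\a,m_{-\a})$. One can raise either argument by one, keeping the other fixed, by adding a small positive vector to a suitable slope. Hence $\Lambda$ is increasing in each argument.

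Since $G$ is adjoint, for each $n$ there is a cocharacter $\sigma$ of $A$ with $\la\sigma,\a\ra=n$. By Theorem \ref{thm:lattices}(2),
$$\Lambda(k+n,k-n)=\bar\Sh_{(\sigma,k)}^{-1}\,\Lambda(0,0).$$
Now $\Pi/\a$ is a unit in $P_\a$, and $\la\sigma,w\kappa\ra-\la\sigma,s_\a w\kappa\ra=n\la\a^\vee,w\kappa\ra$. So by Lemma \ref{lm:seidel}, $\Lambda(k+n,k-n)$ is the set of $f\in\a^{-k}\bigoplus_wP_\a$ that satisfy \eqref{eq:congruence}.

If $m_\a+m_{-\a}$ is odd, write the pair as $(k+n+1,k-n)$. By monotonicity, $\Lambda(k+n+1,k-n)$ contains
$$\Lambda(k+n,k-n)+\Lambda(k+n+1,k-n-1),$$
and it is contained in
$$\Lambda(k+n+1,k-n+1)\cap\Lambda(k+n+2,k-n).$$
In each line, the two modules have the same pole order, and their congruences have exponents $n$ and $n+1$. As $q_{\a,w}\neq1$, these congruences are independent for each pair $\{w,s_\a w\}$. So the sum and the intersection both equal $\a^{-k}\bigoplus_wP_\a$.
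\end{proof}

Since $\bar L_v$ is free, an element of $\bar L_v$ lies in $\m\bar L_v$ precisely if all functionals $\bar L_v\to P$ send it into $\m$. The dual module $\bar L_v^\vee$ lies in $\bar L_\eps^\vee=H^A_*(\B)\otimes P$ when $v>0$. Thus
\begin{equation}\label{eq:dual}
\FF(v)\textrm{ is the annihilator of the image of }\bar L_v^\vee\to H_*(\B).
\end{equation}

\subsection{Springer fibres}

\begin{proof}[Proof of Theorem \ref{thm:springer}(1)]
As $v>0$ and $h\leq1$, each pair $(m_\a,m_{-\a})$ is $(0,0)$, $(1,0)$ or $(0,1)$, and $m_\a=1$ precisely if $\g_\a\subset\fu$. By Theorem \ref{thm:gkm},
\begin{equation}\label{eq:twin}
\bar L_v=\{f\in{\textstyle\bigoplus_w}P:\ f_w\equiv f_{s_\a w}\bmod\a\ \textrm{ whenever }\g_\a\not\subset\fu\textrm{ and }\g_{-\a}\not\subset\fu\}.
\end{equation}

\emph{Step 1: a geometric model for $\bar L_v^\vee$.}
Let $Z=\pi^{-1}(\fu)$, a closed subvariety of $\B\times\fu$. A Borel subgroup containing $A$ for which $x$ is dominant preserves $\fu$. So $Z$ restricts to a vector bundle over each Schubert cell of that subgroup. Thus the equivariant Borel--Moore homology $H_*^{A,BM}(Z)$ is free, and it surjects onto $H_*^{BM}(Z)$. Consider
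$$\iota:\ H_*^{A,BM}(Z)\otimes P\to H_*^{A,BM}(\B\times\fu)\otimes P\cong H_*^A(\B)\otimes P,$$
where the second map is the Thom isomorphism. By the localisation theorem, $\iota$ is injective. We claim that its image is $\bar L_v^\vee$. Both are free, so it is enough to compare them at primes of height one. At a prime not generated by a root, both are spanned by the classes $[w]$ of the fixed points.

At the prime $(\a)$, the localisation theorem lets us replace $Z$ by the fixed locus of the torus $(\ker\a)^\circ$. The fixed locus of that torus in $\B$ is the disjoint union of the lines $\P^1$ joining $w$ to $s_\a w$. Suppose first that $\fu$ contains neither $\g_\a$ nor $\g_{-\a}$. The fixed locus in $Z$ is then the union of these lines, and the Euler class of $\fu$ is a unit in $P_\a$. So the image is $H_*^A(\B)\otimes P_\a$, which is dual to $\Lambda(0,0)$.

Suppose instead that $\g_\a\subset\fu$. Each component of the fixed locus in $Z$ is
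$$(\P^1\times0)\cup(\{w\}\times\g_\a),$$
where $w$ is the one of the two fixed points on the line whose Borel subalgebra contains $\g_\a$. Up to units, the classes of the two pieces map to $\a[\P^1]=\pm([w]-[s_\a w])$ and to $[w]$. So the image is spanned by the classes of the fixed points, and it is dual to $\Lambda(1,0)=\bigoplus_wP_\a$. This proves the claim.

By \eqref{eq:dual}, it remains to show that the maps
$$H_*^{BM}(Z)\to H_*^{BM}(\B\times\fu)\cong H_*(\B)\qquad\textrm{and}\qquad H_*(\B_e)\to H_*(\B)$$
have the same image.

\emph{Step 2: comparison with $\B_e$.}
The Thom isomorphism is given by intersecting with $\B\times\{y\}$, for any $y\in\fu$. Taking $y=e$ shows that the first map factors through the second.

Conversely, $H_*(\B_e)$ is spanned by the classes of irreducible subvarieties $C\subset\B_e$ \cite{DLP}. The space $\fu$ consists of nilpotent elements, so the orbit of the general element $e$ meets it in a dense subset. Choose an irreducible subvariety $S\subset G$ on which $g\mapsto\mathrm{Ad}_g(e)$ is a dominant and generically finite map to $\fu$. Let $Z_C\subset Z$ be the closure of the image of
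$$S\times C\to Z,\qquad(g,b)\mapsto(gb,\mathrm{Ad}_g(e)).$$
Its fibre over a general $y\in\fu$ is a non-empty finite union of translates $gC$. Each of these is homologous to $C$ in $\B$, as $G$ is connected. So $[Z_C]$ maps to a positive multiple of $[C]$ in $H_*(\B)$.
\end{proof}

\begin{rmk}
For $G=PGL_n$, the congruences \eqref{eq:twin} describe the equivariant cohomology of a manifold of isospectral Hermitian staircase matrices \cite{AB}. So in this range the Floer groups of $T^*\B$ are the cohomology groups of the twins of regular semisimple Hessenberg varieties, which give the unicellular LLT polynomials \cite{MS}.
\end{rmk}

\subsection{The unit}

\begin{proof}[Proof of Theorem \ref{thm:springer}(2)]
As $h>1$, we have $m_\a+m_{-\a}\geq1$ for all $\a$. So $\bar L_v\supset\bigoplus_wP$ by Theorem \ref{thm:gkm}. An equivariant class of positive degree has all its components $f_w$ in $\m$, so it lies in $\m\bar L_v$. Thus $\FF(v)\supset H^{>0}(\B)$, and we must decide whether $1\in\FF(v)$.

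Each element of $\bar L_v^\vee$ has the form $f\mapsto\sum c_wf_w$ with $c_w\in P$. By \eqref{eq:dual}, the unit survives precisely if $\sum c_w\notin\m$ for some such functional. Let $\mathcal H$ be the set of hyperplanes in the statement. For $\a>0$, the hyperplane $\{\a=n\}$ belongs to $\mathcal H$ precisely if $m_\a\geq1+n$ and $m_{-\a}\geq1-n$. So $\mathcal H$ contains $m_\a+m_{-\a}-1$ hyperplanes in the direction $\a$. The module $\Lambda(1+n,1-n)$ is spanned by $\bigoplus_wP_\a$ and the elements $\a^{-1}(\mathbf 1_w-q_{\a,w}^{\,n}\mathbf 1_{s_\a w})$, where $\mathbf 1_w$ denotes the standard basis of $\bar V$. So a functional is integral on it precisely if
\begin{equation}\label{eq:c}
c_w\equiv q_{\a,w}^{\,n}\,c_{s_\a w}\mod\a\qquad\textrm{for all }w.
\end{equation}

Suppose the hyperplanes in $\mathcal H$ pass through a point $y$. No two of them are parallel, so $m_\a+m_{-\a}\leq2$ for all $\a$. The constants $c_w=T^{\la y,w\kappa\ra}$ satisfy \eqref{eq:c} for each hyperplane in $\mathcal H$, so they define an element of $\bar L_v^\vee$. Their sum is non-zero, as the characteristic is zero. So the unit survives.

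Suppose there is no common point. Let the affine Weyl group act on $\k^W$ as follows: the map $y\mapsto w'y+\tau$ sends $(c_w)$ to $(T^{\la\tau,w\kappa\ra}c_{w'^{-1}w})$. Take an element of $\bar L_v^\vee$, and let $c\in\k^W$ be its reduction modulo $\m$. By monotonicity of $\Lambda$, \eqref{eq:c} holds for every hyperplane in $\mathcal H$. This says that $c$ is fixed by the group $W'$ generated by the reflections in these hyperplanes.

The group $W'$ has no fixed point in $\mathfrak a_\R$, so it is infinite, and it contains a translation by some $\tau\neq0$. This vector lies in the span of the coroots of the hyperplanes in $\mathcal H$, so $\a(\tau)\neq0$ for one of them. Conjugating the corresponding reflection by the translation gives a reflection in a parallel hyperplane. Hence $W'$ contains the translation by a non-zero multiple of $\a^\vee$. This multiplies each $c_w$ by a non-trivial power of $q_{\a,w}$. So $c=0$, and the unit dies.
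\end{proof}

\end{document}
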